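\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[The structure of codimension one foliations]
{Codimension one foliations on projective manifolds are transversely
projective or pulled back from surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Cerveau and Lins Neto: a singular holomorphic
foliation of codimension one on a complex projective manifold is
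transversely projective, or is the rational pull-back of a foliation on a
surface. Brunella's alternative follows: a foliation on $\C P(n)$ without
invariant algebraic hypersurface is pulled back from $\C P(2)$.

The proof takes place on a threefold. Using heights and Ueda theory, we show
that the singular curves in a transcendental separatrix have negative
definite intersection form, unless the foliation is a pull-back. In the
negative definite case, we construct local Godbillon-Vey triples with
logarithmic poles and conclude by Hodge theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension at least
two. A {\it foliation} $\F$ on $X$ will always be singular, holomorphic and
of codimension one. It is thus defined by a non zero rational $1$-form
$\omega_0$ with $\omega_0\wedge d\omega_0=0$. One can find rational
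$1$-forms $\omega_1,\omega_2$ such that
\begin{equation}\label{E:triple}
d\omega_0=\omega_0\wedge\omega_1,\qquad d\omega_1=\omega_0\wedge\omega_2 .
\end{equation}
We call $(\omega_0,\omega_1,\omega_2)$ a {\it triple} for $\F$; it is the
beginning of a Godbillon-Vey sequence. The foliation is {\it transversely
projective} if some triple also satisfies $d\omega_2=\omega_1\wedge\omega_2$,
and {\it transversely affine} if some triple has $\omega_2=0$. We prove the
following.

\begin{thm}\label{T:Main}
Let $\F$ be a foliation on a complex projective manifold $X$. Then at least
one of the following holds:
\begin{itemize}
\item $\F$ is the pull-back, by a dominant rational map $X\dashrightarrow S$,
of a foliation on a projective surface $S$;
\item $\F$ is transversely projective.
\end{itemize}
\end{thm}

We refer to this conclusion as {\it the alternative}. It is known as the
conjecture of Cerveau and Lins Neto; see \cite{Cerveau}, and
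\cite[Conjecture 1.2]{Barbosa} for a recent statement. Cerveau, Lins Neto,
Loray, Pereira and Touzet \cite{CLLPT} established it when $\F$ has a finite
Godbillon-Vey sequence, and when $\omega_0\wedge\omega_1\wedge\omega_2=0$. It
was also known for foliations of degree at most three on projective spaces
\cite{CL}, and for those with pseudo-effective conormal bundle
\cite{Touzet}. There are related structure theorems for foliations with
numerically trivial canonical bundle \cite{LPT2} or with a compact leaf
\cite{CLPT}.

The main result of \cite{CLLPT} reduces the case of a compact complex
manifold to the projective case, as soon as a transversal vector field
exists. Together with Theorem \ref{T:Main}, it gives the

\begin{cor}\label{C:compact}
If a foliation on a compact complex manifold is generically transversal to
some meromorphic vector field, then it is transversely projective or is the
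meromorphic pull-back of a foliation on a projective surface.
\end{cor}

A transversely projective foliation on $\C P(n)$ has an invariant
hypersurface \cite[\S2.3]{CLLPT}, and unirational surfaces are rational.
Hence we also obtain the statement conjectured by Brunella (see
\cite{Cerveau}, and \cite{CRS} for local versions).

\begin{cor}\label{C:Brunella}
A foliation on $\C P(n)$ leaves an algebraic hypersurface invariant, or is
the rational pull-back of a foliation on $\C P(2)$.
\end{cor}

Transversely projective foliations were classified by Loray, Pereira and
Touzet \cite[Theorem D]{LPT1}. Their list now extends to all foliations.

\begin{cor}\label{C:list}
Every foliation on a projective manifold is
\begin{itemize}
\item the rational pull-back of a foliation on a surface,
\item or defined by a closed rational $1$-form on a generically finite cover,
\item or the rational pull-back of a tautological Riccati foliation over a
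polydisk Shimura modular orbifold.
\end{itemize}
\end{cor}

Theorem \ref{T:Main} reduces to the case where $X$ is a threefold and, by
Cano's theorem \cite{Cano}, $\F$ has simple singularities. Two invariant
surfaces, the {\it separatrices}, then pass through each singular curve. Some
separatrices are algebraic. The other ones, called {\it transcendental}, are
only formal surfaces along a connected union of singular curves (see
\S\ref{S:simple}). We call such a separatrix {\it negative} if the
intersection matrix of these curves in it is negative definite.

\begin{thm}\label{T:separatrix}
Let $\F$ be a foliation with simple singularities on a projective threefold.
If some transcendental separatrix is not negative, then $\F$ is the rational
pull-back of a foliation on a surface.
\end{thm}

It is classical that positive self-intersection forces a surface to be
algebraic (see \cite{Bost}, and \cite{Spicer} for separatrices). The point
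here is self-intersection zero. We show that a normal bundle of infinite
order has the same effect as a positive one, because N\'eron-Tate heights
grow much faster than the coefficients of the solutions of an algebraic
differential equation.

The second step produces local triples with controlled poles. Let $D$ be a
simple normal crossing divisor. A {\it logarithmic structure} for $\F$
consists of triples of sections of $\Omega^1_X(\log D)$ on the members of an
open covering, related by the changes \eqref{E:changes} below with $u$ a unit
and $g,h$ holomorphic. The forms $\omega_0$ then glue to a section of
$\Omega^1_X(\log D)\otimes N$ for a line bundle $N$; this section may vanish
on a divisor. The letter $H$ will always denote an ample class.

\begin{thm}\label{T:negative}
Let $\F$ be a foliation with simple singularities on a projective threefold,
all of whose transcendental separatrices are negative. Then, on a smooth
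generically finite cover, $\F$ has a logarithmic structure with
$N^2\cdot H=0$.
\end{thm}

\begin{thm}\label{T:log}
A foliation on a projective threefold which has a logarithmic structure with
$N^2\cdot H=0$ satisfies the alternative.
\end{thm}

These three theorems are proved in sections \ref{S:separatrix},
\ref{S:negative} and \ref{S:log}, which are independent of each other.
Theorem \ref{T:Main} is deduced from them in \S\ref{S:reduction}.

\section{Background and first steps}

\subsection{Triples \cite{CLLPT}}

A triple determines a form $\omega_3$, modulo $\omega_0$, such that
\begin{equation}\label{E:omega3}
d\omega_2=\omega_0\wedge\omega_3+\omega_1\wedge\omega_2,\qquad
d\omega_3\equiv2\,\omega_1\wedge\omega_3 \mod \omega_0 .
\end{equation}
Any two triples are related by a composition of the changes
\begin{equation}\label{E:changes}
\left\{\begin{aligned}
\tilde\omega_0&=\omega_0/u\\
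\tilde\omega_1&=\omega_1+du/u\\
\tilde\omega_2&=u\,\omega_2
\end{aligned}\right.
\qquad
\left\{\begin{aligned}
\tilde\omega_0&=\omega_0\\
\tilde\omega_1&=\omega_1+g\omega_0\\
\tilde\omega_2&=\omega_2+g\omega_1-dg+(\tfrac12g^2+h)\omega_0 .
\end{aligned}\right.
\end{equation}
They replace $\omega_3$ by $u^2\omega_3$ and by $\omega_3-dh+2h\omega_1$
respectively. Changes of the second kind compose by adding the pairs $(g,h)$,
and conjugation by the first kind turns $(g,h)$ into $(ug,u^2h)$.

We shall use three known facts.
\begin{itemize}
\item[(a)] If $\omega_0\wedge\omega_1\wedge\omega_2=0$ for some triple, then
the alternative holds \cite[Theorem 1.3]{CLLPT}.
\item[(b)] If an algebraic subvariety of codimension $k$ tangent to $\F$
passes through a very general point, then $\F$ is a rational pull-back from a
variety of dimension $\le k$ \cite[Lemma 2.4]{LPT2}.
\item[(c)] If a dominant pull-back of $\F$ is transversely projective, then
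so is $\F$ (Casale; see \cite[\S2.3]{CLLPT}).
\end{itemize}
By (b) and (c), it suffices to prove the alternative on a generically finite
cover.

\begin{lem}\label{L:criteria}
The alternative holds in each of the following cases:
\begin{enumerate}
\item $\omega_2\wedge d\omega_2=0$ for some triple;
\item the restriction of $\F$ to a very general fibre of a rational map onto
a curve is transversely projective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\omega_0\wedge\omega_2\wedge\omega_3=0$. If $\omega_2$ or
$\omega_3$ is a multiple of $\omega_0$, then $\F$ is transversely projective.
Otherwise a change of the first kind gives $\omega_3\equiv\omega_2$ modulo
$\omega_0$. Comparing the two relations \eqref{E:omega3}, we get
$\omega_0\wedge\omega_1\wedge\omega_2=0$, and (a) applies.

(2) A very general fibre is isomorphic, with its foliation, to the geometric
generic fibre. After a finite base change, we therefore have a triple with
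$\omega_3\equiv a\,df$ modulo $\omega_0$, where $f$ is a non constant
function on the curve. We may assume $a\ne0$. By \eqref{E:omega3},
$(da-2a\omega_1)\wedge df\wedge\omega_0=0$. So the form
$\omega=\sqrt a\,\omega_0$, defined on a cover, satisfies
$d\omega\wedge df=0$. Choose a rational vector field $v$ with $\omega(v)=1$
and $df(v)=0$. The last two forms of the triple
$(\omega,L_v\omega,L_v^2\omega)$ are multiples of $df$, and (a) applies.
\end{proof}

\subsection{Simple singularities and separatrices \cite{Cano,CC}}
\label{S:simple}

Let $\dim X=3$. A singular point is {\it simple} if, in formal coordinates,
the conormal bundle $N_\F^*$ is generated by $x_1\cdots x_\tau\,\theta$,
where
\begin{equation}\label{E:simple}
\theta=\sum_{i=1}^\tau a_i\frac{dx_i}{x_i},\qquad \tau\in\{2,3\},
\end{equation}
and one of the following holds.
\begin{itemize}
\item The $a_i$ are constants which are non resonant, that is, satisfy no non
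trivial linear relation with coefficients in $\mathbb N$.
\item $a_i=p_i+\alpha_i\psi(x_1^{p_1}\cdots x_\tau^{p_\tau})$, where the
$p_i\in\mathbb N$ are not all zero, $\psi\ne0$ is a series with $\psi(0)=0$,
and the constants $\alpha_i$ with $p_i=0$ are non resonant.
\end{itemize}
By \cite{Cano}, all singularities become simple after finitely many blow-ups
with smooth centres. The {\it branches} $x_i=0$ are the only invariant formal
surfaces at a simple point, and their double locus is $\Sing(\F)$. By
\cite{CC}, they glue to a normal crossing divisor in the formal completion of
$X$ along $\Sing(\F)$.

We blow up once more the triple points, and then the singular curves. The
singularities remain simple, the singular curves and the components of this
formal divisor become smooth, and negativity is unaffected. A component lying
in an algebraic surface is replaced by that irreducible surface, which is
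smooth and invariant; it is an {\it algebraic separatrix}. The other
components are the {\it transcendental separatrices}.

Linearizing $\F$ along a separatrix $S$ gives a flat meromorphic connection
on its normal bundle. On the branch $x_i=0$, the connection form is, up to
sign, $\sum_{k\ne i}(a_k/a_i)\,dx_k/x_k$. We say that $S$ is {\it weak} along
a singular curve $Z\subset S$ if this form has a multiple pole along $Z$.
Otherwise we denote its residue by $\lambda(S,Z)$; it is a constant and does
not belong to $\Q_{<0}$. The curve $Z\subset S\cap S'$ is {\it non
degenerate} if neither $S$ nor $S'$ is weak along it, and then
$\lambda(S,Z)\lambda(S',Z)=1$. If $S'$ is weak along $Z$, the transverse type
is a saddle-node and $\lambda(S,Z)=0$. We call $S$ {\it regular} if it is
nowhere weak. The following facts are read on \eqref{E:simple}.
\begin{itemize}
\item[(S1)] Locally the connection form is $dQ$ plus a logarithmic form,
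where $Q$ generates $\cO_S(I)$ for an effective divisor $I$ supported exactly
on the curves along which $S$ is weak. The functions $Q$ are well defined
modulo $\cO_S$, so $\cO_S(I)$ is trivial on $I$. In particular $I^2=0$.
\item[(S2)] If $S$ is regular, then $S|_S+\sum_Z\lambda(S,Z)Z$ has degree zero
on every compact curve of $S$. This is the residue theorem (Camacho-Sad
formula).
\item[(S3)] At a triple point $S\cap S'\cap S''$, suppose that $S$ is regular
and $S\cap S'$ is non degenerate. Then $S'$ is not weak along $S'\cap S''$,
and $\lambda(S',S'\cap S'')=\lambda(S,S\cap S'')/\lambda(S,S\cap S')$.
\end{itemize}

\subsection{Reduction to Theorems \ref{T:separatrix}, \ref{T:negative} and
\ref{T:log}}\label{S:reduction}

These theorems and Cano's theorem prove Theorem \ref{T:Main} in dimension
three. In dimension $\ge4$, apply the induction hypothesis to a very general
member of a Lefschetz pencil. If the restriction of $\F$ is transversely
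projective, use Lemma \ref{L:criteria}(2). If it is pulled back from a
surface, then an algebraic curve tangent to $\F$ passes through a very
general point of $X$. By (b), $\F$ comes from a variety of smaller dimension,
and we conclude by induction again.

\section{Proof of Theorem \ref{T:separatrix}}\label{S:separatrix}

Let $\Sigma$ be a transcendental separatrix which is not negative, and let
$Z_j$ be its singular curves. We shall show that a divisor supported on the
$Z_j$ moves in $\Sigma$. The letters $c,C$ denote positive constants.

\subsection{The intersection form}

Vanishing on $\Sigma$ to order $n$ along all the $Z_j$ imposes $O(n(n+d))$
conditions on $H^0(X,\cO(dH))$. Restriction to $\Sigma$ is injective. So for
large $d$ there is a section $s_d$ with
\begin{equation}\label{E:order}
cd^{3/2}\le\operatorname{ord}_{Z_j}(s_d|_\Sigma)<\infty\qquad
\text{for all }j .
\end{equation}
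If the matrix $(Z_j\cdot Z_k)$ had a positive eigenvalue, the
Perron-Frobenius theorem would give an effective divisor $W$ with all
$W\cdot Z_j>0$. Intersecting $W$ with the divisor of $s_d$ would contradict
\eqref{E:order}. The matrix is therefore negative semidefinite, and its
kernel is spanned by a divisor $W=\sum w_jZ_j$ with all $w_j>0$. Put
$L=\cO_\Sigma(W)$. If $\Sigma$ is not regular, we take $W=I$; then $L$ is
trivial on $W$ by (S1).

Everything is defined over a finite extension $K$ of a field
$\Q(\mathbf t)=\Q(t_1,\dots,t_m)$ of rational functions; we enlarge $K$ when
needed. Each embedding $K\to\C$ gives a foliation with the same algebraic
properties, but the convergence of $\Sigma$ may depend on the embedding.

\subsection{The coefficients of a regular separatrix}

Assume that $\Sigma$ is regular and fix $Z=Z_j$. Choose $x,y,z\in K(X)$ such
that $z$ is non constant on $Z$, and $x,y$ are parameters at the generic
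point of $Z$ with $\Sigma$ tangent to $y=0$. Put $w=y/x$. Then $\Sigma$ is
given by a series $w(x)\in xK(Z)[[x]]$. Restricting $\F$ to $dz=0$ gives a
Briot-Bouquet equation
\begin{equation}\label{E:BB}
xw'=\mu w+\sum_{a\ge1\text{ or }b\ge2}c_{ab}\,x^aw^b,\qquad
\mu=-1-\lambda(\Sigma,Z)\notin\mathbb N .
\end{equation}
Given finitely many elements of $K(Z)$, including $\mu,z,\mathbf t$, say that
an element has {\it size} $\le B$ if it is a polynomial in them, of degree
$\le B$, with integer coefficients whose absolute values sum to at most
$e^B$. The right hand side of \eqref{E:BB} is an algebraic series. By
Eisenstein's theorem, we may choose these elements so that $c_{ab}$ has size
$O(a+b)$.

The next lemma is of a classical kind: see Popken's bound for denominators,
and \cite{SS,Druel} for $p$-adic convergence.

\begin{lem}\label{L:size}
Put $q_n=\prod_{k\le n}(k-\mu)^{\lfloor n/k\rfloor}$.
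\begin{enumerate}
\item The coefficients of order $\le n$ of all the series $q_nw^b$ have size
$O(n\log^2n)$.
\item $\Sigma$ converges for every embedding $K\to\C$, and for every absolute
value on $K$ extending a $p$-adic Gauss norm of $\Q(\mathbf t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The recursion given by \eqref{E:BB} writes the coefficient of $x^n$ in $w^b$
as a sum of products $\prod_vc_{a_vb_v}/(k_v-\mu)$, indexed by at most $C^n$
labelled forests with at most $2n$ vertices. The vertex $v$ has $b_v$
children, and its weight $k_v$ is $a_v$ plus the sum of their weights. A
child has smaller weight than its parent. So the vertices of weight $k$ are
the roots of disjoint subtrees, and there are at most $n/k$ of them. Since
$\sum(a_v+b_v)\le3n$ and $\sum_{k\le n}(n/k)\log(2k)=O(n\log^2n)$, we get
(1).

For (2), we bound $\prod_v|k_v-\mu|^{-1}$ by $C^n$. This is clear over $\C$.
For a Gauss norm, an element of $K$ lying in $\Q_p$ is algebraic over $\Q$,
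so Liouville's inequality gives $|k-\mu|\ge ck^{-C}$. The positive integers
$k$ with $|k-\mu|\le p^{-l}$ are thus at least $g=cp^{l/C}$, and at mutual
distance at least $g$. By induction on $n$, a tree of weight $n$ has at most
$\max(0,2n/g-1)$ vertices with such weights (the counting lemma of Siegel and
Brjuno). Summing over $l$ gives the bound.

Hence $\Sigma$ converges near every compact or affinoid part of $Z$ which
avoids a fixed finite set. Near a point of this set, $\Sigma$ is a graph in
algebraic local coordinates, with coefficients regular on $Z$. The maximum
principle gives convergence there too.
\end{proof}

\begin{lem}\label{L:height}
The restriction of $L$ to each $Z_j$ is a torsion line bundle.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is regular. Suppose that $L|_Z$ has infinite
order, with $Z=Z_j$. Let $d$ be large, $n=\lfloor d^{5/4}\rfloor$ and
$B=n\log^2n$. We look for $P\in\Z[\mathbf t,x,w,z]$, of degree $\le B$ in
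$\mathbf t$ and $\le d$ in $(x,w,z)$, with $P(\mathbf t,x,w(x),z)=O(x^n)$.
Multiply by $q_n$, expand in a basis of $K(Z)$ over $\Q(\mathbf t,z)$, and
clear denominators. We obtain $O(nB^{m+1})$ linear equations, with integer
coefficients bounded by $e^{CB}$, in at least $cd^3B^m$ unknowns. As
$nB=o(d^3)$, Siegel's lemma gives a solution $P\ne0$ with coefficients
bounded by $e^{CB}$. Since $\Sigma$ is transcendental,
\[
P|_\Sigma=s\,x^i+O(x^{i+1}),\qquad 0\ne s\in K(Z),\quad i\ge n,
\]
and $q_is$ has size $O(i\log^2i)$.

The divisor of $P|_\Sigma$ has the form $V+R'-dA$. Here $V$ is supported on
the $Z_k$, the divisors $R'$ and $A$ are effective and contain no $Z_k$, and
$A$ is fixed. Intersecting with $W$ gives $R'\cdot Z_k=O(d)$. Hence
$V\cdot Z_k=O(d)$ for all $k$, and $V=(i/w_j)W+O(d)$. Outside a fixed finite
set $E\subset Z$, the divisor of $s$ is $R'|_Z$. Let $R$ be the part of
$R'|_Z$ outside $E$. Then $\deg R=O(d)$ and, in the $\Q$-span of finitely
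many fixed divisor classes on $Z$,
\begin{equation}\label{E:class}
[R]=-(i/w_j)[L|_Z]+O(d).
\end{equation}
Take $E$ to be the preimage under $z$ of a set defined over $\Q(\mathbf t)$.
The numerator of the norm of $q_is$ to $\Q(\mathbf t,z)$ is then a non zero
polynomial $\Psi\in\Z[\mathbf t,z]$, of degree and logarithmic height
$O(i\log^2i)$, which vanishes on $z_*R$ with multiplicities.

By N\'eron's specialization theorem \cite[\S11.1]{Serre}, there is a
specialization $\mathbf t\mapsto\mathbf a\in\Q^m$, independent of $d$, at
which our fixed data have good reduction and $L|_Z$ keeps infinite order.
Extend the lexicographic valuation in $\mathbf t-\mathbf a$ to $\overline K$,
and let $\overline R$ be the reduction of $R$. The finite part of
$z_*\overline R$ consists of roots of the lowest non zero Taylor coefficient
of $\Psi$ at $\mathbf a$. This is a polynomial in $z$ of degree and height
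$O(i\log^2i)$. So $\sum_{Q\in\overline R}h(z(Q))=O(i\log^2i)$.

Fix a base point $Q_0$ on the specialized curve. The N\'eron-Tate height
$\hat h$ of its Jacobian is a non negative quadratic form which vanishes only
on torsion points, and $\hat h(Q-Q_0)\le C(h(z(Q))+1)$. By \eqref{E:class}
and the Cauchy-Schwarz inequality,
\[
(ci-Cd)^2\le\hat h\Big(\sum_{Q\in\overline R}(Q-Q_0)\Big)
\le\deg R\sum_{Q\in\overline R}\hat h(Q-Q_0)\le Cd\,i\log^2i .
\]
This is impossible for $i\ge\lfloor d^{5/4}\rfloor$ and $d$ large.
\end{proof}

\subsection{The gluing constants}

Replace $W$ by a multiple, so that $L$ is trivial on each $Z_j$. Then $W$ has
local equations $F_\alpha$ with
$F_\alpha/F_\beta=\chi_{\alpha\beta}(1+n_{\alpha\beta})$, where
$n_{\alpha\beta}$ vanishes on the $Z_j$ and $\chi$ is a constant cocycle on
their dual graph. Let $M$ be a common multiple of the $w_j$. An $M$-th root
of $\chi$ and the binomial series define a cover $f_\alpha^M=F_\alpha$.
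Normalize it, take the minimal resolution and keep one connected component.
By the usual semistable reduction, we get a smooth formal surface
$\tilde\Sigma\to\Sigma$ in which the $f_\alpha$ define a reduced nodal curve
$\tilde W$ with smooth components $\tilde Z_j$. After blowing up a point if
necessary, each component contains a node. The surface $\tilde\Sigma$
converges whenever $\Sigma$ does, and \eqref{E:order} holds on it.

When $\tilde\Sigma$ converges, we cover a neighborhood of $\tilde W$ by two
kinds of charts:
\begin{itemize}
\item for each node $e$, a unit bidisc with coordinates $(x,y)$ and
$f_e=xy$, up to a constant factor;
\item for each component, the product of a disc with coordinate $f_j$ by the
complement $Z_j^\circ$ in $\tilde Z_j$ of smaller discs around the nodes.
\end{itemize}
The second kind exists because $Z_j^\circ$ is Stein or affinoid (see
\cite{Kiehl} for the latter case). There are no triple overlaps.

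The next two lemmas extend results of Ueda \cite{Ueda1,Ueda2} and Koike
\cite{Koike}, which concern complex surfaces and special dual graphs.

\begin{lem}\label{L:toric}
The class of $\chi$ is torsion.
\end{lem}

\begin{proof}
Suppose not; then $\Sigma$ is regular. By Kronecker's theorem, $\log|\chi|$
is not a coboundary for one of the absolute values in Lemma
\ref{L:size}(2). We work over a complete algebraically closed extension of
$K$ for it. For a node $e$ on $\tilde Z_j$, write $|f_j|=e^{-c_{je}}|xy|$
along $\tilde W$.

{\it A polygon.} Consider real numbers $\eta_j$, with one of them fixed to be
$0$, and real numbers $\sigma'_{je}$ with $\sum_e\sigma'_{je}=0$ for each
$j$. On $\tilde Z_j$ minus the nodes there is a harmonic function $\ell_j$,
depending linearly on $\sigma'$, with
\[
\ell_j=-\sigma'_{je}\log|x|+\ell_{je}+o(1)
\]
at the node $e$, where $\tilde Z_j=\{y=0\}$ and $\tilde Z_k=\{x=0\}$. In the
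ultrametric case we use the potential theory of \cite{Thuillier}, and the
term $o(1)$ is zero if the discs are small. For $\rho$ large, put
\[
a_{je}=\eta_j-c_{je}+\ell_{je},\qquad
\sigma_{je}=\frac{a_{ke}-a_{je}}{\rho+a_{ke}} .
\]
We solve the equations $\sigma'_{je}=\sigma_{je}+\varepsilon$ for the
unknowns $(\eta,\rho\sigma',\rho\varepsilon)$. At $1/\rho=0$ they form an
invertible linear system: it says that $\rho\varepsilon=0$, and that
$\rho\sigma'$ is the harmonic representative of the cocycle $c_{je}-c_{ke}$
on the graph. This representative is not zero. The implicit function theorem
gives a solution for large $\rho$. Since
\[
\sigma_{je}+\sigma_{ke}=-\frac{(a_{ke}-a_{je})^2}{(\rho+a_{je})(\rho+a_{ke})},
\]
summing all the equations shows that $\varepsilon\ge c\rho^{-2}$. In the
complex case, the term $o(1)$ is $\operatorname{Re}\varphi(x)$ with $\varphi$
holomorphic and $O(1/\rho)$. We absorb it by taking
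$x\exp(\varphi(x)/(1-\sigma'_{je}))$ as new coordinate, and likewise for $y$.

{\it The maximum principle.} Put $u=-\log|x|$ and $v=-\log|y|$. Near $e$, the
set $\{-\log|f_j|=\rho+\eta_j+\ell_j\}$ is given by
\begin{equation}\label{E:wall}
u+v=\rho+a_{je}+\sigma'_{je}u\qquad(0\le u\le1).
\end{equation}
Over $\C$ there is an error $O(e^{-\rho})$, negligible compared with
$\varepsilon$. The segment joining the corners $(0,\rho+a_{je})$ and
$(\rho+a_{ke},0)$ has equation $u+v=\rho+a_{je}+\sigma_{je}u$.

Fix $\rho$. Let $s$ be a section of $\cO(dH)$, non zero on $\tilde\Sigma$,
vanishing to order $i$ along $\tilde W$. Let $\|s\|$ be its maximum on all
the corner tori. The following estimates hold up to factors $C^d$, which come
from local generators of $\cO(H)$. The logarithm of the maximum of $|s|$ on
the circle $-\log|f_j|=\rho+\eta_j+\ell_j(z)$ is subharmonic in $z$. So
$\|s\|$ is bounded by the maximum of $|s|$ on the tori \eqref{E:wall} with
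$u=1$. By logarithmic convexity, $|s|\le\|s\|$ over each segment. On the tori
\eqref{E:wall} with $u=1$, the modulus of $y$ is $e^{-\varepsilon}$ times its
value on the segment. The Schwarz lemma in $y$ thus gives
$\|s\|\le C^de^{-\varepsilon i/2}\|s\|$. Hence $i=O(d)$, contradicting
\eqref{E:order}.
\end{proof}

\subsection{The Ueda classes: convergent case}

We may now assume $\chi=1$. A system $(f_\alpha)$ of local equations of
$\tilde W$ has {\it order} $n$ if $f_\alpha\equiv f_\beta$ modulo $f^{n+1}$;
ours has order $1$. The functions $f_\alpha^{-n}-f_\beta^{-n}$ are then
regular and define the {\it Ueda class}
$u_n\in H^1(\tilde W,\cO_{\tilde W})$. If $u_n=0$, corrections of order
$f^{n+1}$ give a system of order $n+1$. Two systems of order $n$ differ,
modulo $f^{n+1}$, by a substitution with constant coefficients. So the
vanishing of $u_n$ does not depend on the system.

\begin{lem}\label{L:Ueda}
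If $\Sigma$ converges for some embedding $K\to\C$, then all the $u_n$ vanish.
\end{lem}

\begin{proof}
Suppose $u_n\ne0$. We construct a strictly pseudoconcave neighborhood of
$\tilde W$. By Andreotti's theorem \cite{Andreotti}, any three meromorphic
functions on it are algebraically dependent, which contradicts the
transcendence of $\Sigma$.

Choose the charts so that $f_j$ and $f_e=xy$ form a system of order $n$. In
each transition map, keep the formula for the coordinate along $\tilde Z_j$
and replace the other one by $f_e=f_j$. This defines a family of curves over
a disc, with smooth fibres $Y_f$ for $f\ne0$. Put $\rho=-\log|f|$. On the
necks $xy=f$ we use the coordinate $z=\log x$ and the metric $|dz|$, which we
glue to fixed metrics on the $Z_j^\circ$. Derivatives are taken with respect
to $z$ and $\log f$. The fibres have bounded geometry and diameter $O(\rho)$.
Hence their Green operators, and the derivatives of these in $\log f$, are
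bounded by powers of $\rho$ in H\"older norms. Let $\varpi$ be a smooth
weight comparable to $1$ on the $Z_j^\circ$ and to $|x|+|y|+1/\rho$ on the
necks. Its integral on $Y_f$ is bounded.

{\it Step 1.} Put $\gamma_{ej}=f_e^{-n}-f_j^{-n}$. We claim that there are
functions $b_j,b_e$, harmonic on the fibres, with $b_j-b_e=\gamma_{ej}$ and
\begin{equation}\label{E:b}
\partial\bar\partial b=O(\rho^{-2}),\qquad db=O(\varpi),\qquad
\int_{Y_f}|b_{\bar z}|^2\ge c/\rho .
\end{equation}
Moreover, over the $Z_j^\circ$, their derivatives in $\log f$ are
$O(\rho^{-2})$ in every $C^k$ norm.

Given complex constants $\kappa_j$ and $\sigma_{je}=-\sigma_{ke}$ with
$\sum_e\sigma_{je}=0$, there is a harmonic function $b_j$ on $Z_j^\circ$ such
that, near each node,
\[
b_j-\gamma_{ej}|_{f=0}
=\sigma_{je}\log|x|+\kappa_j+l_{je}(\sigma)+\beta_{je}(x).
\]
Here $\beta_{je}$ is harmonic on the disc and vanishes at $0$, and both
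$\beta_{je}$ and $l_{je}$ are affine in $\sigma$. On the neck, let $b_e$ be
the right hand side plus $\beta_{ke}(y)$. This is symmetric in $j$ and $k$
exactly when
\[
\rho\,\sigma_{je}=\kappa_j-\kappa_k+l_{je}(\sigma)-l_{ke}(\sigma).
\]
As in the previous proof, once one $\kappa_j$ is fixed, these equations
determine $(\kappa,\rho\sigma)$ as analytic functions of $1/\rho$. The jump
conditions now hold up to $O(|f|)$. We make them exact by a cut-off and
restore harmonicity by the Green operator; this is possible because
holomorphic jumps carry no flux. The correction and its derivatives are
$O(|f|\rho^C)$. Before the correction, $b$ is a combination of pluriharmonic
functions whose coefficients are analytic in $1/\rho$, with
$\sigma=O(1/\rho)$. This gives all the upper bounds. If
$\lim\rho\sigma\ne0$, one neck contributes $c/\rho$ to the integral.
Otherwise $b$ tends to a cochain on $\tilde W$, continuous at the nodes, with
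coboundary $\gamma|_{\tilde W}$. It is not holomorphic since $u_n\ne0$, so
the integral is at least $c$. The claim is proved.

{\it Step 2.} Go back to $\tilde\Sigma$, and put $g=f^{-n}$ in each chart. On
overlaps, the functions $g+b$ agree up to $O(|f|^n\rho^{-2})$, together with
their derivatives. Patch them into a function $G$. The complex tangent line
to a level set of $|G|^2$ is spanned by a vector
$\xi=\partial_z+O(\varpi)\partial_g$, where
$\partial_g=-n^{-1}f^n\partial_{\log f}$. Since $b_{z\bar z}=0$, the Levi
form of $|G|^2$ on $\xi$ is
\[
|\xi G|^2+|\bar\xi G|^2
+2\operatorname{Re}\big(\bar G\,\partial\bar\partial G(\xi,\bar\xi)\big)
\ \ge\ \Lambda:=|b_{\bar z}|^2-C\rho^{-2}\varpi .
\]
By \eqref{E:b}, the mean value $\Lambda_0$ of $\Lambda$ on $Y_f$ is at least
$c\rho^{-2}$. Solve $\phi_{z\bar z}=\Lambda_0-\Lambda$ on each fibre, and
transfer $\phi$ to $\tilde\Sigma$ by a partition of unity. The function
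$\phi$ and its derivatives are $O(\rho^C)$. Replacing $|G|^2$ by
$|G|^2+\phi$ therefore changes $\xi$ by $O(|f|^n\rho^C)\partial_g$, and the
new Levi form is at least $\Lambda_0-O(|f|^n\rho^C)>0$. So
$\tilde W\cup\{|G|^2+\phi>R\}$ is strictly pseudoconcave for large $R$.
\end{proof}

\subsection{The Ueda classes: divergent case}

Non trivial Stokes data restrict the monodromy along the polar divisor; for
linear connections this idea is used in \cite{LPT1}. We combine it with two
arithmetic arguments.

\begin{lem}\label{L:divergent}
If $\Sigma$ diverges for every embedding $K\to\C$, then all the $u_n$ vanish.
\end{lem}

\begin{proof}
By Lemma \ref{L:size}, $\Sigma$ is not regular. So $W=I$, and $I$ pulls back
to $M\tilde W$. Let $\mathcal E$ be the pull-back to $\tilde\Sigma$ of the
normal bundle of $\Sigma$, with cocycle $g_{\alpha\beta}$ on an affine
covering. Its horizontal sections satisfy $d\log\delta_\alpha=a_\alpha$,
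where $a_\alpha-a_\beta=d\log g_{\alpha\beta}$ and
\[
a_\alpha=dQ_\alpha+\sum_j\lambda_j\frac{d\tilde x_j}{\tilde x_j}
+\kappa_\alpha .
\]
Here $\tilde x_j$ is an equation of $\tilde Z_j$, the form $\kappa_\alpha$ is
closed and regular, and $Q_\alpha=c_0f_\alpha^{-M}(1+O(f))$ for a constant
$c_0\ne0$.

{\it Step 1: the local equation.} Choose algebraic local coordinates
$(x_1,x_2,y)$ on $X$ such that $t=x_1^ax_2^b$, with $a>0$ and $b\ge0$, defines
$I$, and $y|_\Sigma$ is divisible by $t^4$. Put $y=t^3w$. Substitution in
\eqref{E:simple} shows that $\Sigma$ is the graph of the formal solution of
\begin{equation}\label{E:doubly}
t\,x_1\,\partial w/\partial x_1=\Phi(x_1,x_2,w),
\end{equation}
where $\Phi$ is algebraic and regular, $\Phi(x,0)=O(t)$, and
$\partial\Phi/\partial w$ is a unit. Solving \eqref{E:doubly} by $t$-adic
iteration involves no division by integers. So $\tilde\Sigma$, $\mathcal E$
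and the $a_\alpha$ are defined, to all orders, over a finitely generated
smooth $\Z$-algebra $R$.

{\it Step 2: the Stokes phenomenon.} By \cite{CMS}, the formal solution of an
equation \eqref{E:doubly} with $\partial\Phi/\partial w$ invertible is
$1$-summable in the monomial $t$; for $b=0$ this is the classical theorem
with a parameter. Absorb a unit in $x_1$, so that $t=1/Q_\alpha$ to high
order. The singular directions are then those where $Q_\alpha$ is real and
negative. The sums are integral surfaces of $\F$. Each of them is the only
solution tending to zero in the directions where $e^{Q_\alpha}$ is large, so
the sums glue from chart to chart.

Since $\Sigma$ diverges, there is a singular value of $\arg f$ at which the
two lateral sums differ. They are defined over the connected sector where
$\arg f$ is close to this value. By uniqueness of leaves, their difference
$\delta_\alpha$ vanishes nowhere on this sector. Subtracting their equations
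shows that $d\log\delta_\alpha$ is asymptotic to $a_\alpha$, and
$\delta_\alpha/\delta_\beta$ is asymptotic to $g_{\alpha\beta}$. Integration
around the necks gives $\lambda_j-\lambda_k\in\Z$. After twisting
$\mathcal E$ by a divisor supported on $\tilde W$, we can write
$a_\alpha=dQ_\alpha+\lambda\,df_\alpha/f_\alpha+\kappa_\alpha$. The limits
$\epsilon_\alpha=\lim\delta_\alpha e^{-Q_\alpha}f_\alpha^{-\lambda}$ are then
holomorphic units on open sets of $\tilde W$, on which
\begin{equation}\label{E:Stokes}
d\log\epsilon_\alpha=\kappa_\alpha,\qquad
\epsilon_\alpha/\epsilon_\beta=g_{\alpha\beta}\,e^{Q_\beta-Q_\alpha}.
\end{equation}

{\it Step 3: transcendence.} Let $v\in H^1(\tilde W,\cO_{\tilde W})$ be the
class of $Q_\alpha-Q_\beta$. By \eqref{E:Stokes},
$\exp(v)=[\mathcal E|_{\tilde W}]$ in the semi-abelian variety
$\Pic^0(\tilde W)$. This holds for every embedding of $K$. Spreading out over
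a variety defined over $\overline\Q$, it holds at all generic complex points,
hence at the algebraic points by continuity. On a semi-abelian variety over
$\overline\Q$, the exponential of a non zero algebraic tangent vector is
never algebraic (Lang's form of the Hermite-Lindemann theorem
\cite[Ch.~III]{Lang}). Therefore $v=0$.

We can now arrange that $Q_\alpha-Q_\beta$ vanishes on $\tilde W$. Then
$(\epsilon_\alpha)$ is a holomorphic, hence algebraic, trivialization of
$\mathcal E|_{\tilde W}$. Change frames so that $\epsilon_\alpha=1$. Then
$g_{\alpha\beta}=1$ on $\tilde W$, and formal integration gives
$\kappa_\alpha=dh_\alpha$ with $h_\alpha=O(f)$. Thus
\begin{equation}\label{E:log}
(Q_\alpha+h_\alpha)-(Q_\beta+h_\beta)+\lambda\log(f_\alpha/f_\beta)
=\log g_{\alpha\beta}.
\end{equation}

{\it Step 4: reduction modulo $p$.} Assume that $(f_\alpha)$ has order $n$.
Enlarging $R$, we may suppose that $f_\alpha$, $Q_\alpha$, $\kappa_\alpha$,
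$g_{\alpha\beta}$ and $\lambda$ are defined over $R$, and that $\tilde W$
stays reduced and nodal over $R$. Map $R$ to the Witt vectors of a finite
field of odd characteristic $p>n$, and work modulo $f^{pn}$.

Expand $h_\alpha$ in formal coordinates in which $f$ is $x$ or $xy$. In each
of its monomials, one exponent lies between $1$ and $pn-1<p^2$. Since
$dh_\alpha$ is integral, $ph_\alpha$ is integral. Its differential vanishes
modulo $p$, so $ph_\alpha\equiv\zeta_\alpha^p$ modulo $(p,f^{pn})$ for a
regular function $\zeta_\alpha$. Also, if $\gamma=O(f)$ is integral,
\[
p\log(1+\gamma)\equiv\Big(\sum_{l<n}(-1)^{l-1}\gamma^l/l\Big)^p
\mod (p,f^{pn}).
\]
Multiply \eqref{E:log} by $p$, reduce, and take $p$-th roots. We obtain
$\log g_{\alpha\beta}\equiv\zeta_\alpha-\zeta_\beta$ modulo $(p,f^n)$. So the
class of $\log g_{\alpha\beta}$ in $H^1(n\tilde W,\cO)$ vanishes at a dense
set of closed points of $\operatorname{Spec}R$. It therefore vanishes in
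characteristic zero.

By \eqref{E:log}, we can now add regular functions to the $Q_\alpha$ so that
they agree modulo $f^n$. The functions $(Q_\alpha/c_0)^{-1/M}$ form a system
of order $n+M>n$. Hence $u_n=0$.
\end{proof}

\subsection{Conclusion}

All Ueda classes vanish, so $\tilde W$ is the divisor of a global function
$f$ on $\tilde\Sigma$. This makes $\tilde\Sigma$ a proper flat formal family
of curves over $\C[[f]]$. By Grothendieck's existence theorem, the family and
its map to $X$ are algebraic. Its generic fibre is a curve over $\C((f))$,
mapped non trivially to $X$ and tangent to $\F$. Its image is Zariski dense,
because $\Sigma$ is transcendental. So $X$ is covered by algebraic curves
tangent to $\F$, and (b) concludes the proof. \qed

\section{Proof of Theorem \ref{T:negative}}\label{S:negative}

By (S1), a negative separatrix is regular. It converges by Lemma
\ref{L:size}(2), whose proof only uses regularity; over $\C$ this is the
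Briot-Bouquet theorem. By (S2), its residues are rational, hence non
negative. We shall often use the following consequence of the Hodge index
theorem: if a curve $Q$ in a projective surface supports a divisor of
positive square, then any set of curves disjoint from $Q$ has negative
definite intersection matrix.

\subsection{The class of a transcendental separatrix}

Fix a transcendental separatrix $S_0$. Its {\it class} is the set of
separatrices joined to $S_0$ by a chain of non degenerate singular curves.
The identity \eqref{E:Bochner} below is a discrete Bochner formula, in the
spirit of Garland \cite{Garland}.

\begin{lem}\label{L:class}
The class of $S_0$ can be written $\{S_0,\dots,S_n\}$ in such a way that:
\begin{enumerate}
\item for $j\ge1$, $S_j$ is algebraic and regular, and the curve
$Q_j=S_j\cap\bigcup_{i<j}S_i$ supports a divisor of positive square in $S_j$;
\item there are positive rational numbers $m_0=1,m_1,\dots,m_n$ such that
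$\lambda(S_j,Z)=m_k/m_j$ for $Z\subset S_j\cap S_k$. Here $m_k=0$ if $S_k$ is
outside the class.
\end{enumerate}
\end{lem}

\begin{proof}
Build a sequence $S_0,S_1,\dots$ by adding, as long as possible, a separatrix
$S_j$ such that the union $Q_j$ of its non degenerate curves of intersection
with the previous ones supports a divisor of positive square. Such an $S_j$
is not negative, so it is algebraic.

By induction, $S_j$ is regular with rational residues. Indeed, by (S3), it is
not weak and has rational residues along the singular curves which meet
$Q_j$. The other singular curves of $S_j$ have negative definite intersection
matrix. So $I=0$ by (S1), and their residues are rational by (S2).

Let $S_0,\dots,S_n$ be the final sequence. Near a point of its union, the
residues assign rational weights $m_k\ge0$ to the branches, up to a common
positive factor. Take real numbers $u_0,\dots,u_n$, and set $u_k=0$ for the
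other separatrices. Put $U_k=m_k^{-3/2}u_k$ whenever $m_k>0$. Using only the
branches of positive weight, define on each separatrix the real divisor
\[
P_j=m_j^{1/2}\sum_{k\ne j}m_k(U_k-U_j)\,S_k|_{S_j}.
\]
It involves only curves lying in $S_0\cup\dots\cup S_n$, and it does not
depend on the common factor. Symmetrizing in $j,k,l$, we find
\begin{equation}\label{E:Bochner}
\begin{aligned}
\sum_jP_j^2&=\sum_{j,k,l}m_jm_km_l(U_k-U_j)(U_l-U_j)\,S_jS_kS_l\\
&=\frac12\sum_{j\ne k}m_jm_k(U_k-U_j)^2\,S_jS_k\Big(\sum_lm_lS_l\Big)=0 .
\end{aligned}
\end{equation}
The sums are computed one double curve or triple point at a time, each term
being independent of the common factor. The last equality is (S2).

Suppose that $P_j\cdot H=0$ for $1\le j\le n$. We claim that $P_j=0$ for
$0\le j\le n$. All the $P_j^2$ are $\le0$: for $j=0$ by negativity, for
$1\le j\le n$ by the Hodge index theorem, and for the other $j$ because the
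sequence cannot be extended. By \eqref{E:Bochner} they all vanish, and so
$P_0=0$. Suppose that $P_i=0$ for $i<j$. At a point of such an $S_i$, all
branches of positive weight have the same value $U$. The support of $P_j$ is
therefore disjoint from $Q_j$, and $P_j^2=0$ forces $P_j=0$. This proves the
claim.

The $n$ equations $P_j\cdot H=0$ have a non zero solution $(u_0,\dots,u_n)$.
By the claim, $u_k=\lambda(S_j,Z)^{3/2}u_j$ for every non degenerate curve
$Z\subset S_j\cap S_k$ with $j\le n$. So none of $u_0,\dots,u_n$ vanishes,
and the sequence is the whole class. Take $m_j=(u_j/u_0)^{2/3}$.
\end{proof}

Let $Z_0$ be the union of the singular curves of $S_0$. Consider the real
oriented blow-up of $X$ along the separatrices. Let $T$ be its part over
$Z_0\cup S_1\cup\dots\cup S_n$, and let $T_0$ be the part over $Z_0$. Both
are connected, and $T$ has the homotopy type of a tubular neighborhood with
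the separatrices removed.

\begin{lem}\label{L:Lefschetz}
For any local system of complex affine spaces on $T$, every section over
$T_0$ extends to $T$.
\end{lem}

\begin{proof}
We first show that $T_0$ has connected preimage in any connected finite cover
of $T$. The cover extends to a ramified cover of a tubular neighborhood, with
abelian quotient singularities, so that rational intersection numbers are
defined. Consider the components of the preimage of $\sum m_jS_j$, weighted
by their multiplicities. Those over $S_0$ are negative. The other ones
inherit property (1) of Lemma \ref{L:class}. The identity \eqref{E:Bochner}
and the claim following it hold with the same proofs. Thus, imposing one
linear equation for each compact component forces all the $U_j$ to be equal.
The space of solutions has dimension one, so there is only one component over
$S_0$.

The local system is an affine action of $\pi_1(T)$, and the section is a
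point fixed by $\pi_1(T_0)$. Suppose that some element moves this point. The
action is defined over a finitely generated ring, and the point is still
moved modulo a suitable maximal ideal. Its orbit over the finite residue
field defines a connected finite cover in which $T_0$ has disconnected
preimage, a contradiction.
\end{proof}

\subsection{Construction of the triples}

Let $D$ be the union of the algebraic separatrices and put $\cN=N_\F(-D)$.
Let $\Delta$ be the sum of the $\Q$-divisors $\sum_{j\ge1}m_jS_j$ over all
transcendental separatrices. Separatrices in different classes are disjoint,
since they are regular. In particular, at most one transcendental branch
$x_i=0$ passes through a given point, and then $a_i(0)\ne0$. So $\cN^*$ is
generated by $x_i\theta$ or by $\theta$, and it is a subbundle of
$\Omega^1_X(\log D)$. Denote the quotient bundle by $\Omega^1_\F$.

If $\omega_0$ is a local generator of $\cN^*$, there is a logarithmic vector
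field $v$ with $\omega_0(v)=1$. Then $(\omega_0,L_v\omega_0,L_v^2\omega_0)$ is
a logarithmic triple, and any two logarithmic triples starting with a
generator differ by holomorphic changes. This is a logarithmic structure, but
$\cN^2\cdot H$ need not vanish. We shall replace $\cN$ by $\cN(\Delta)$.

Let $\cT_1$ be the sheaf of logarithmic pairs $(\omega_0,\omega_1)$ modulo
the changes $u$. Let $\cT_2$ be the sheaf of logarithmic triples modulo the
changes $u$ and $(g,0)$. Then $\cT_k$ is a torsor under $\cN^{*k}$. By
\eqref{E:omega3} and \eqref{E:changes}, the formula
\[
\nabla=-\omega_{k+1}\otimes\omega_0^k\ \in\ \Omega^1_\F\otimes\cN^{*k}
\]
defines a flat connection on $\cT_k$ along $\F$, whose linear part is the
Bott connection. Put $\cI_r=\cO_X(-\lceil r\Delta\rceil)$, and let
$\cI_{r+}$ be $\cI_{r+\varepsilon}$ for small $\varepsilon>0$. These ideals
are stable under logarithmic vector fields.

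\begin{lem}\label{L:lift}
Let $k\in\{1,2\}$ and $0\le r<k$. Every global flat section of $\cT_k$ modulo
$\cI_r$ lifts to a global flat section modulo $\cI_{r+}$.
\end{lem}

\begin{proof}
We treat one class at a time. Let $Y$ be the union of the $S_j$, $j\ge1$,
with $rm_j\in\Z$. Let $Y'$ be the union of the other members of the class,
including $S_0$. The lifts form a torsor with flat connection under the line
bundle $\mathcal L=\cN^{*k}\otimes\cI_r/\cI_{r+}$ on $Y$.

Near a point of $Y\cup Y'$, there are holomorphic equations $x_i$ of the
branches, and a logarithmic form $\theta$ defining $\F$, such that
\[
\theta\equiv dt/t\quad\text{modulo the ideal of }Y\cup Y',\qquad
t=\prod x_i^{m_i}.
\]
Indeed, by \eqref{E:simple} we can normalize the residues of $\theta$ along
$Y\cup Y'$ to be the $m_i$. Then $\theta-dt/t$ restricts to compatible closed
holomorphic forms on these branches. Their primitives glue, and we absorb the
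result in one of the $x_i$. Along $Y\cup Y'$, the symbol $\log t$ is well
defined up to constants. So $t^r$ and $t^r\log t$ span a local system $V$ of
rank two on $T$.

Sections of $\mathcal L$ are series of monomials $x^\nu\theta^k$, with
coefficients depending on the remaining coordinates. On such a monomial,
$\nabla$ is the product with $\sum\nu_i\,dx_i/x_i$ modulo $dt/t$. If $\nu$ is
not proportional to $m=(m_i)$, this part of the de Rham complex is acyclic. A
homotopy is the contraction with $(v\cdot\nu)^{-1}\sum v_ix_i\partial_i$,
where $v$ is taken from a fixed rational basis of $m^\perp$; it preserves
convergence. If $\nu$ is proportional to $m$, then $\nu=rm$, since
$\nu_j=rm_j$ for some branch of $Y$. This cannot happen at a point of $Y'$.
On an algebraic branch of $Y'$ the number $rm_j$ is not an integer, and on
$S_0$ the exponent is at least $k>r$.

Hence there is a unique flat lift near $Y\cap Y'$. At a point of
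$Y\setminus Y'$, the Poincar\'e lemma gives a flat lift provided that we
allow additional terms $t^r\theta^k\sum c_i\log x_i$ with constant $c_i$. Two
such generalized lifts differ by a section of $V\theta^k$. They thus form a
$V$-torsor on the part of $T$ over $Y\setminus Y'$. This torsor is
trivialized near $Y'$, so it extends to $T$, trivially over a neighborhood of
$Y'$.

By Lemma \ref{L:Lefschetz}, the trivial section over $T_0$ extends to $T$.
Over the algebraic part of $Y'$ the extension is still the trivial section,
because the local monodromy of $V$ has no invariant vector. Over
$Y\setminus Y'$ it contains no logarithm, because it is single valued. It is
the required lift.
\end{proof}

Apply the lemma with $k=1$, starting from $r=0$. After finitely many steps we
get a flat section of $\cT_1$ modulo $\cI_1$. Thus we have local pairs which
differ by functions $g\in\cI_1$, and which can be completed by forms
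$\omega_2\in\cI_1\Omega^1_X(\log D)$. For these triples, $h$ and $\omega_3$
vanish modulo $\cI_1$. They define a flat section of $\cT_2$ modulo $\cI_1$,
which the lemma lifts modulo $\cI_2$. After adding elements of
$\cI_1\omega_0$ to the forms $\omega_2$, we have
\[
\omega_2\in\cI_1\Omega^1_X(\log D),\qquad g\in\cI_1,\qquad h\in\cI_2 .
\]
Take a Kawamata cover $\pi:X'\to X$, finite and smooth, such that
$\pi^{-1}(D)$ has simple normal crossings and $\pi^*\Delta$ is an integral
divisor. Let $y$ be a local equation of $\pi^*\Delta$. The triples
$(y\omega_0,\ \omega_1-dy/y,\ \omega_2/y)$ are logarithmic on $X'$, and they
are related by the holomorphic functions $g/y$ and $h/y^2$. They form a
logarithmic structure with $N=\pi^*(N_\F-D+\Delta)$.

\subsection{The square of $N$}

Restrict $\F$ to a general very ample surface. The Baum-Bott, Camacho-Sad and
G\'omez-Mont--Seade--Verjovsky formulas \cite[Ch.~2 and 3]{Brunella} express
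$(N_\F-D+\Delta)^2$ as a sum of local terms. At a tangency point with the
regular part of $\F$ there is a holomorphic first integral, and the term is
zero. At a point of a singular curve, number the branches $1,2$. Let
$\delta_i$ be the weight $m$ of the branch if it belongs to one of the
classes, and $0$ otherwise; thus $\delta_i=1$ on a transcendental branch. The
local term is
\begin{multline*}
BB-2\sum_i(1-\delta_i)(CS_i+GSV_i)\\
+\sum_i(1-\delta_i)^2CS_i+2(1-\delta_1)(1-\delta_2).
\end{multline*}
At a non degenerate point, $GSV_i=1$ and $BB=CS_1+CS_2+2$. The term equals
$CS_1\delta_1^2+2\delta_1\delta_2+CS_2\delta_2^2$. It vanishes, since either
$\delta_1=\delta_2=0$ or $CS_1=1/CS_2=-\delta_2/\delta_1$. At a saddle-node
with weak branch $2$, we have $\delta_2=0$, $CS_1=0$, $GSV_1=1$ and
$BB=2\,GSV_2+CS_2$. The term vanishes again. Hence $N^2\cdot\pi^*H=0$. \qed

\section{Proof of Theorem \ref{T:log}}\label{S:log}

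We write line bundles additively when convenient, and put
$(A,B)=A\cdot B\cdot H$. This form has exactly one positive direction on the
real N\'eron-Severi space, and distinct prime divisors pair non negatively.
Let $\mathcal P$ be the cone of classes $P$ with $(P,P)\ge0$ and $(P,H)\ge0$.
Two classes of $\mathcal P$ pair non negatively, and they are proportional if
they pair to zero. Recall also that logarithmic $1$-forms with values in a
unitary flat bundle on $X$ are closed \cite{Timmerscheidt}.

The following lemma is close to the results of Touzet \cite{Touzet}.

\begin{lem}\label{L:Higgs}
Let $P\in\mathcal P$ be a line bundle. Any non zero map
$\eta:P\to\Omega^1_X(\log D)$ is integrable and defines a transversely
projective foliation.
\end{lem}

\begin{proof}
If $P$ is numerically trivial, it is unitary flat. Then $\eta$ is closed and
defines a transversely affine foliation. Otherwise $(P,H)>0$. After a finite
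cover, write $P=2Q$. The logarithmic Higgs bundle $Q\oplus Q^*$, with the
nilpotent field $\eta$, is stable, and $\mathrm{ch}_2\cdot H=(Q,Q)\ge0$. By
Mochizuki \cite[Theorems 1.4 and 1.7]{Mochizuki}, a stable logarithmic Higgs
bundle with $c_1=0$ has $\mathrm{ch}_2\cdot H\le0$, and carries a tame
pluriharmonic metric when equality holds. Being graded, ours comes from a
complex variation of Hodge structure on $X\setminus D$. The flat bundle and
its Hodge subbundle are meromorphic along $D$ \cite{Schmid}, and the second
fundamental form is $\eta$. The connection matrix in an adapted rational
frame gives a projective triple.
\end{proof}

If $-N\in\mathcal P$, apply the lemma to $\omega_0$. So we may assume
$N\in\mathcal P$ and $(N,H)>0$. Suppose that a finite \'etale cover of $X$
fibres over a curve, with fibres numerically proportional to $N$. Unless $\F$
is this fibration, $\omega_0$ restricts to a general fibre as a non zero
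logarithmic form with numerically trivial coefficients. The restricted
foliation is transversely affine, and Lemma \ref{L:criteria}(2) applies.

We now assume that there is no such fibration. By Totaro's theorem and its
proof (\cite{Totaro}; see also \cite[\S2]{LPT1}), connected effective
divisors numerically proportional to $N$ then have the following properties,
on $X$ and on its finite \'etale covers.
\begin{itemize}
\item[(T1)] No three of them are pairwise disjoint.
\item[(T2)] Two disjoint ones are linearly independent in $\Pic(X)_\Q$.
\item[(T3)] The restriction of $\Pic^0(X)_\Q$ to the support of any of them
is injective. (Otherwise a quotient of the Albanese map contracts the
divisor, and its image is a curve.)
\end{itemize}

The cocycles $g$ and $h$ define classes $\xi_k\in H^1(X,N^{*k})$, $k=1,2$,
and so extensions
\[
0\to\cO_X\to E_k\to N^k\to0 .
\]
As in the method of Bogomolov and Reider, we discuss their $H$-stability.

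Suppose that $E_k$ is not stable. A saturated destabilizing line subsheaf has
the form $N^k(-B_k)$, with $B_k$ effective. Then $\xi_k$ is the coboundary of
a meromorphic cochain with polar divisor $B_k$. For any such cochain, the
leading coefficient is a non zero section of $N^{*k}(B_k)$ on each component
$F$ of its polar divisor, so
\begin{equation}\label{E:leading}
(kN-B_k,F)\le0 .
\end{equation}
The square of $kN-2B_k$ is $-4(kN-B_k,B_k)\ge0$. Hence
\begin{equation}\label{E:cone}
kN-2B_k\in\mathcal P .
\end{equation}

Suppose that $E_k$ is stable. Its discriminant has degree zero, so
$\mathbb P(E_k)$ is unitary flat, by the Donaldson-Uhlenbeck-Yau theorem. If
the monodromy is not dense in $PU(2)$, it is virtually abelian, and $E_k$
ceases to be stable on a finite \'etale cover. After such covers, two cases
remain.

\medskip
\noindent{\bf First Case: neither $E_1$ nor $E_2$ is stable.}

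Modify the triples by the two meromorphic cochains. They are now related by
changes of the first kind only, so they define a global rational triple. By
\eqref{E:changes}, its form $\omega_2$ gives a map
\[
N(-B)\to\Omega^1_X(\log D),\qquad B=\max(2B_1,B_2).
\]
If $N-B\in\mathcal P$, then $\omega_2$ is integrable by Lemma \ref{L:Higgs},
and Lemma \ref{L:criteria}(1) concludes.

By \eqref{E:leading}, $(2N-B,F)\le0$ for each component $F$ of $B$. So $N-B$
has non negative square. If the support of $B$ is negative definite, it is
orthogonal to an interior point of $\mathcal P$, and $N-B\in\mathcal P$.

Otherwise the Perron-Frobenius theorem gives an effective divisor $M\ne0$,
supported on $B$, which pairs non negatively with all prime divisors. Then
$M\in\mathcal P$ and
\[
0\ge(M,2N-B)\ge(M,N-2B_1)+(M,N-B_2).
\]
By \eqref{E:cone}, the last two terms vanish. Suppose that $(M,M)>0$. Then
$N\equiv2B_1\equiv B_2$. By \eqref{E:leading} and $(N,N)=0$, the class $N$ is
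orthogonal to every component of $B$, hence to $M$, which is absurd. So no
such $M$ has positive square, and the support of $B$ is negative
semidefinite. It follows that $M$ is orthogonal to its components, and that
$N$, $B_1$ and $B_2$ are numerically proportional to $M$. By Zariski's lemma,
each connected component of the support carries a unique $\Q$-divisor
numerically equal to $N$, and $B_1,B_2$ are combinations of these divisors.
If the support is connected, then $B$ is $2B_1$ or $B_2$, and
\eqref{E:cone} concludes.

By (T1), there remains the case of two such divisors $A$ and $A'$. Consider a
cochain for $\xi_k$ with polar divisor $k(aA+a'A')$. If $a>0$, its leading
coefficient is a section of a line bundle of degree zero on the support of
$A$, so it trivializes this bundle. By (T3), $N=aA+(1-a)A'$ in $\Pic(X)_\Q$.
The same holds for $A'$. By (T2), there is a number $\nu$ such that
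\begin{equation}\label{E:nu}
a\in\{0,\nu\},\qquad a'\in\{0,1-\nu\}
\end{equation}
for all such cochains. For $B_1$ and $B_2$ we have $a+a'\le1/2$, by
\eqref{E:cone}. As both $A$ and $A'$ occur, we get $\nu=1/2$ and, say,
$2B_1=A$ and $B_2=A'$.

The bundle $N^{*2}(A+A')$ is torsion. Pass to an \'etale cover where it is
trivial; $A$ and $A'$ stay connected by (T1). Subtract a multiple of its
generator from the cochain for $\xi_2$, so as to cancel the leading
coefficient along $A'$. The new polar divisor is $A+B'$, with
$0\le B'<A'$. By \eqref{E:leading}, $(B',B')\ge0$, so $B'$ is a multiple of
$A'$. By \eqref{E:nu}, $B'=0$. With the new cochain we have $B=2B_1$, and
\eqref{E:cone} concludes.

\medskip
\noindent{\bf Second Case: some $E_k$ is stable, with dense monodromy.}

The subbundle $\cO_X\subset E_k$ gives an equivariant holomorphic map
$\varphi_k$ from the universal cover of $X$ to $\C P(1)$, and
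$N^k=\varphi_k^*T_{\C P(1)}$. In particular $N$ is semipositive.

We claim that no non zero effective divisor is numerically proportional to
$N$; the argument is borrowed from \cite{LPT1}. On a connected component of
such a divisor, $\varphi_k$ is constant, so the monodromy is abelian. A dense
subgroup of $PU(2)$ contains two squares which do not commute. By Malcev's
theorem, the monodromy group has a finite quotient with the same property,
and its abelian subgroups have index at least $3$. The corresponding cover
contradicts (T1).

The other extension $E_l$ is not stable. Indeed, otherwise $(N,N)=0$ gives
$d\varphi_1\wedge d\varphi_2=0$, and $d\varphi_2/d\varphi_1$ is a meromorphic
section of $N$. Write its divisor as $F-F'$, with $F,F'$ effective and
without common component. Each component is contracted by $\varphi_1$ or
$\varphi_2$, so it is orthogonal to $N$. Then $(F,F)=(F,F')\ge0$, and $F\ne0$
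is proportional to $N$, contradicting the claim.

Since $N$ is nef, \eqref{E:cone} gives $(N,lN-2B_l)=0$. So $B_l$ is
proportional to $N$. Hence $B_l=0$, that is, $\xi_l=0$.

If $\xi_1=0$, the forms $\omega_1$ can be chosen to define a logarithmic
connection on the line bundle $N$. On a projective manifold such a connection
is flat, by Hodge theory. So $\F$ is transversely affine.

If $\xi_2=0$, we may take $h=0$ in all the changes. The Riccati forms
$dz+\omega_0+z\omega_1+\frac12z^2\omega_2$ then glue to a logarithmic
connection on $\mathbb P(E_1)$. In the basis
$\partial_z,z\partial_z,\frac12z^2\partial_z$, its curvature is, up to sign,
$(0,0,\omega_0\wedge\omega_3)$. It differs from the unitary flat connection
by a logarithmic form $(\phi_0,\phi_1,\phi_2)$ with values in the adjoint
bundle. This form is closed for the unitary connection. So the curvature is
also, up to sign,
\[
(\phi_0\wedge\phi_1,\ \phi_0\wedge\phi_2,\ \phi_1\wedge\phi_2).
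\]
If $\phi_0\ne0$, the vanishing of the first two entries implies that of the
third, and our triples are projective. If $\phi_0=0$, the unitary connection
itself gives projective triples starting with $\omega_0$. In both cases a
rational trivialization adapted to $\cO_X\subset E_1$ gives a global
projective triple. This proves Theorem \ref{T:log}, and with it Theorem
\ref{T:Main}. \qed

\section{Examples}

The following examples show where familiar foliations occur in the proof.

\begin{example}\rm
Take a foliation on $\C P(2)$ with hyperbolic singularities and no invariant
algebraic curve, and pull it back to $\C P(2)\times C$ for a curve $C$. All
separatrices are transcendental, and the singular curves have
self-intersection zero in them. This is the situation of Theorem
\ref{T:separatrix}.
\end{example}

\begin{example}\rm
Blow up a point where $\F$ has the local first integral $x^2+y^2+z^2$, and
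suppose that the cone is not contained in an algebraic surface. Its strict
transform $S_0$ meets the exceptional plane $S_1$ along a conic, whose
self-intersection is $-2$ in $S_0$ and $4$ in $S_1$. Here $m_1=2$. Near
$S_1$, the bundle $N_\F(-S_1)$ is $\cO(-2S_1)$, and adding $\Delta=2S_1$
makes it trivial.
\end{example}

\begin{example}\rm
Let $S$ be a smooth compact quotient of the bidisc by an irreducible lattice
of $PSL(2,\mathbb R)^2$, and let $\F$ be the suspension of the projection to
the first factor. It falls in the First Case of section \ref{S:log}: the
divisor $B_1$ is the section given by the first coordinate, and $\omega_2$
defines the corresponding foliation of $S$. The suspension of a dense
representation in $PU(2)$ falls in the Second Case.
\end{example}

\end{document}
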